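\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathbf e}

\begin{document}

\title{Asymptotic enumeration and ratio limit laws\\ for convex lattice polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N(n)$ be the number of convex lattice polygons of area $n/2$, counted up to affine automorphisms of $\ZZ^2$. Arnold raised the problem of estimating $N(n)$ in 1980. We obtain an asymptotic formula with relative error $o(1)$, of the form $N(n)\sim Cn^{-\beta}\exp(\kappa n^{1/3})$. We also prove that $N(n+1)/N(n)=1+(\kappa/3+o(1))n^{-2/3}$ and that $N(n)$ is eventually log-concave.

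Moreover, we find the limit law of the lattice width of a random polygon and its limit shapes, which are not ellipses. The results extend to polygons with a given number of lattice points or of interior lattice points, and we give an asymptotic formula for centrally symmetric polygons. The proofs apply Khintchine's probabilistic method to a chain of expansive multisets.
\end{abstract}

\section{Summary and historical remarks}

A \emph{polygon} is the convex hull of a finite subset of $\ZZ^2$ not contained in a line. Two polygons are \emph{equivalent} if an affine automorphism of $\ZZ^2$ maps one onto the other. Let $A(P)$ be the area of $P$ and $\partial(P)$ the number of lattice points on its boundary. Fix $\epsilon\in\{-1,0,1\}$, call
$$s(P)=2A(P)+\epsilon\,\partial(P)$$
the \emph{size} of $P$, and let $N(n)$ be the number of equivalence classes of size $n$. For $\epsilon=0$ we are counting polygons of area $n/2$. By Pick's formula, for $\epsilon=1$ we are counting polygons with $n/2+1$ lattice points, and for $\epsilon=-1$ those with $n/2+1$ interior lattice points. Sizes are multiples of $d:=1+|\epsilon|$, and $n$ tends to infinity through such multiples.

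The width of $P$ with respect to a primitive integer linear form is the length of the image of $P$. The least of these widths is the \emph{lattice width}. The width with respect to the coordinate $y$ is the \emph{height}.

We begin with an identity for polygons of given height. A \emph{chain} $\Lambda$ of height $w$ is a multiset of primitive vectors $(x,j)$, $j\ge1$, whose second coordinates add up to $w$. Placed end to end by increasing slope $x/j$, they form the graph of a convex function of $y\in[0,w]$. Let $X(\Lambda)$ be the sum of the first coordinates. Let $a(\Lambda)$ be twice the area between the graph and its chord, plus $\epsilon$ times the number of vectors. We identify chains that differ by a shear $(x,y)\mapsto(x+iy,y)$, $i\in\ZZ$. Then $a(\Lambda)$ and $X(\Lambda)\bmod w$ are still well defined.

Up to translations and shears, a polygon of height $w$ is described by its left side $\Lambda_1$, the mirror image $\Lambda_2$ of its right side, and the lengths $t_0,t_1\ge0$ of its bottom and top edges. The only constraint on the \emph{quadruple} $(\Lambda_1,\Lambda_2,t_0,t_1)$, and the formula for its size, are
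\begin{equation}\label{quad}
\begin{gathered}
t_0-t_1\equiv X(\Lambda_1)+X(\Lambda_2)\pmod w,\\
s=a(\Lambda_1)+a(\Lambda_2)+(w+\epsilon)(t_0+t_1).
\end{gathered}
\end{equation}
(A few quadruples describe segments. They have $|s|\le2w$ and will not matter.) Let $M_w(n)$ be the number of quadruples of height $w\ge 2$ and size $n$. For a free parameter $\lambda>0$, give each quadruple the probability $e^{-\lambda s}/W$, where $W=\sum e^{-\lambda s}$. With $\ee(\alpha)=e^{2\pi i\alpha}$ we have
\begin{equation}\label{khin}
M_w(n)=e^{\lambda n}\,W\,\PP(s=n)
=e^{\lambda n}\,W\,d\int_{-1/(2d)}^{1/(2d)}\EE\,\ee\big(\alpha(s-n)\big)\,d\alpha .
\end{equation}

This is a representation of Khintchine's type \cite{K}. Granovsky and Stark \cite{GS} used such a representation for expansive multisets. They chose the free parameter to centre the size at $n$, proved a local limit theorem, and compared consecutive integrals to obtain a ratio limit. We follow that plan. The obstacle is that area is a quadratic function of the edges, so $s$ is not a sum of independent variables. We overcome it by cutting a chain into multisets and giving each multiset a parameter that depends on its height.

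Call a nonempty chain with all slopes in $[0,1)$ a \emph{block}, and write $|\beta|$ for the height of a block $\beta$. There are $\varphi(j)$ primitive vectors $(x,j)$ with $0\le x<j$, where $\varphi$ is Euler's function. So the numbers $c_m$ of blocks of height $m$ are given by
$$g(q):=1+\sum_{m\ge1}c_mq^m=\prod_{j\ge1}(1-q^j)^{-\varphi(j)}.$$
Corollary 2 of \cite{GS} shows that the ratio of consecutive multiset counts tends to $1$ whenever the number $a_j$ of components of size $j$ satisfies $j^{r_1-1}\ll a_j\ll j^{r-1}$ with $2r/3<r_1\le r$ (see also \cite{Bl}). Taking $r=2$ and $r_1=3/2$ gives
\begin{equation}\label{cratio}
c_{m+1}/c_m\to1 .
\end{equation}

Arnold \cite{Ar} proved that $n^{1/3}\ll\log N(n)\ll n^{1/3}\log n$ for $\epsilon=0$. B\'ar\'any and Pach \cite{BP} removed the factor $\log n$, and B\'ar\'any and Vershik \cite{BV} extended the upper bound to all dimensions. Liu and Zong \cite{LZ} found the order of the logarithm for $\epsilon=1$ and for centrally symmetric polygons. We know of no sharper published estimates. B\'ar\'any \cite{Ba08} asked whether $n^{-1/3}\log N(n)$ converges, and the same question for the other counts appears in \cite[Remark 2 and Problem 1]{LZ}. Polygons with few interior points were enumerated by Castryck \cite{Ca}.

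More is known when the polygons lie in a fixed box and are not identified under equivalence. B\'ar\'any \cite{Ba95}, Vershik \cite{V} and Sinai \cite{Si} found the logarithmic asymptotics and the limit shape, Sinai by a probabilistic model for the edges. Asymptotic formulae for convex lattice chains were given in \cite{BDJM,BE}. The function $g$, its Mellin transform and the influence of the zeros of $\zeta$ all appear in those two papers. Very elongated polygons, which dominate our count, were found earlier by B\'ar\'any and Tokushige \cite{BT} as the lattice polygons of least area with a given number of vertices.

To state the results, put $F(\sigma)=\log g(e^{-\sigma})$. This is a decreasing, strictly convex bijection of $(0,\infty)$. Let $G$ be its inverse and define
$$\Phi(\tau)=\int_0^1G\big(\tau x(1-x)\big)\,dx,\qquad J(\tau)=\sqrt\tau\,\Phi(\tau),\qquad \tau>0.$$
The function $q(z)=e^{-G(z)}$ inverts $\log g(q)=q+\cdots$. Hence $q(z)/z$ is analytic and positive on $[0,\infty)$, and equals $1$ at $0$. It follows that $\Phi$ is analytic. It is also positive and decreasing, with $\Phi''>0$ and $\Phi(0+)=\infty$. So the equation
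\begin{equation}\label{saddle}
-2\Phi'(\tau)=\omega^{-3}
\end{equation}
defines an analytic bijection $\tau=\tau(\omega)$ of $(0,\infty)$. With this $\tau$, set
$$S(\omega)=\frac{\tau}{\omega^2}+2\omega\Phi(\tau),\qquad
H(\omega)=\frac{1}{32\pi^{5/2}\,\omega^{7/2}\sqrt{\Phi''(\tau)}} .$$

\begin{proposition}\label{max}
The function $S$ attains its maximum, at finitely many points, and
$$\kappa:=\max S=3(\max J)^{2/3}>\kappa_0:=3\big(6\zeta(3)\big)^{1/3}=5.796\ldots$$
\end{proposition}

Let $2k$ be the largest order of a zero of $\kappa-S$, and let $\omega_1,\omega_2,\ldots$ be the zeros of that order. Write $\kappa-S(\omega)\sim b_i(\omega-\omega_i)^{2k}$ as $\omega\to\omega_i$. Let $\Omega\subset(0,\infty)$ be any compact interval whose interior contains all the maxima of $S$.

\begin{theorem}\label{main}
The number of classes of polygons of size $n$ satisfies
\begin{equation}\label{formula}
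N(n)\sim d\,n^{-5/6}\int_\Omega H(\omega)\,e^{n^{1/3}S(\omega)}\,d\omega
\sim d\,C\,n^{-\frac56-\frac1{6k}}\,e^{\kappa n^{1/3}},
\end{equation}
where $C=2\Gamma\big(1+\frac1{2k}\big)\sum_iH(\omega_i)\,b_i^{-1/(2k)}$.
\end{theorem}

The next result concerns differences that are much smaller than the error in (\ref{formula}).

\begin{theorem}\label{ratio}
We have
\begin{align*}
\frac{N(n+d)}{N(n)}&=1+\Big(\frac{\kappa d}3+o(1)\Big)n^{-2/3},\\
\frac{N(n+d)N(n-d)}{N(n)^2}&=1-\Big(\frac{2\kappa d^2}9+o(1)\Big)n^{-5/3}.
\end{align*}
\end{theorem}

\begin{corollary}
Whether polygons are counted by twice the area, by lattice points or by interior lattice points, the counting sequence is eventually strictly increasing and strictly log-concave.
\end{corollary}

Small values must be excluded: for $\epsilon=0$ the table in \cite{LZ} gives $N(4)=7$ and $N(5)=6$.

To describe a typical polygon, put $\Delta(x_0,x)=\min(x_0,x)(1-\max(x_0,x))$ and
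\begin{gather*}
f_\tau(x_0)=\int_0^1\Delta(x_0,x)\,\big|G'(\tau x(1-x))\big|\,dx,\\
\mathcal K_\tau=\{(u,x):0\le x\le1,\ |u|\le f_\tau(x)\}.
\end{gather*}
Since $f_\tau(x)\sim\tau^{-1}x\log(1/x)$ as $x\to0$, the body $\mathcal K_\tau$ is not an ellipse.

\begin{theorem}\label{shape}
Choose a class of size $n$ uniformly at random, and let $w$ be its lattice width.
\begin{itemize}
\item[(i)] The variable $wn^{-1/3}$ converges in law to a distribution on $\{\omega_i\}$ with masses proportional to $H(\omega_i)b_i^{-1/(2k)}$. Given that $wn^{-1/3}$ is near $\omega_i$, the variable $(b_in^{1/3})^{1/(2k)}(wn^{-1/3}-\omega_i)$ converges in law to the density proportional to $\exp(-x^{2k})$.
\item[(ii)] The class has a representative whose image under $(x,y)\mapsto(x/w^2,y/w)$ is at Hausdorff distance $o(1)$, in probability, from $\mathcal K_{\tau(wn^{-1/3})}$.
\end{itemize}
\end{theorem}

Finally, let $N^*(n)$ be the number of classes of size $n$ that are symmetric about a lattice point. Their sizes are multiples of $2d$.

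\begin{theorem}\label{symm}
As $n\to\infty$ through multiples of $2d$,
$$N^*(n)\sim\frac{d\,n^{-1/2}}{2^{9/2}\pi^{3/2}}\int_\Omega
\frac{e^{n^{1/3}S(\omega)/2}}{\omega^{5/2}\sqrt{\Phi''(\tau(\omega))}}\,d\omega
\sim d\,C^*n^{-\frac12-\frac1{6k}}e^{\kappa n^{1/3}/2}$$
for a constant $C^*>0$.
\end{theorem}

In particular, the limits asked for in \cite{Ba08,LZ} exist in the plane. In terms of the size they are $\kappa$ and $\kappa/2$.

\begin{remark}\rm
The integer $k$ is determined by the explicit function $S$, but we have not computed it. The first pair of zeros of $\zeta$ contributes to $F$ an oscillation of amplitude about $10^{-9}\sigma^{-1/2}$ \cite{BE}. Neglecting the other zeros suggests that $k=1$, so that the power of $n$ in (\ref{formula}) would be $n^{-1}$. It also suggests that $\kappa-\kappa_0$ is minute and that the asymptotic regime lies far beyond computation. These suggestions are heuristic, and no proof below uses them.
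\end{remark}

The local limit theorem is proved in Section 2. Proposition \ref{max} and Theorem \ref{main} are proved in Section 3, Theorems \ref{ratio} and \ref{shape} in Section 4, and Theorem \ref{symm} in Section 5.

\section{Asymptotics for polygons of given height}

In this section $w\to\infty$ and $\lambda=\tau/w^2$, where $\tau$ stays in a compact subset of $(0,\infty)$. All estimates are uniform in $\tau$. The letter $c$ denotes a positive constant that may change from line to line.

Group the vectors of a chain by the integer parts $i_1<\dots<i_T$ of their slopes. A shear turns the $l$-th group into a block $\beta_l$. Up to shear, the chain is determined by these blocks and the \emph{gaps} $\nu_l=i_{l+1}-i_l\ge1$. Blocks and gaps are arbitrary, subject to $\sum|\beta_l|=w$. The heights $y_l=|\beta_1|+\dots+|\beta_l|$, $0\le l\le T$, are called \emph{visited}.

Put $\psi(y)=y(w-y)$. A vector $(x,j)$ that starts at height $y$ contributes $x(2y+j-w)$ to twice the area between the chain and its chord. Also $j(2y+j-w)=\psi(y)-\psi(y+j)$. Summation by parts gives
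\begin{equation}\label{dec}
\begin{aligned}
a(\Lambda)&=\sum_{l=1}^{T-1}\nu_l\psi(y_l)+\sum_{l=1}^Tu(\beta_l,y_{l-1}),\\
X(\Lambda)&\equiv-\sum_{l=1}^{T-1}\nu_ly_l+\sum_{l=1}^TX(\beta_l)\pmod w .
\end{aligned}
\end{equation}
Here $u(\beta,y)=(2y-w)X(\beta)+u_0(\beta)$, and $u_0(\beta)$ is the sum of $x(2y'+j)+\epsilon$ over the vectors $(x,j)$ of $\beta$, with $y'$ the starting height inside $\beta$. For $m=|\beta|$ we have $0\le X(\beta)\le m$ and $-m\le u_0\le2m^2$. Hence, for $0\le y\le w$,
\begin{equation}\label{ubound}
u(\beta,y)\ge-2wm,\qquad |u(\beta,y)|\le3wm\ \text{ if }m\le w .
\end{equation}

We now choose the parameter of a block according to its height. For $0\le x\le1$ let
\begin{gather*}
z(x)=\tau x(1-x),\qquad Q(x)=q(z(x)),\\
r(x)=\Big(\sum_{m\ge1}c_mQ(x)^{m-1}\Big)^{-1},\qquad
\mu(x)=r(x)\sum_{m\ge1}mc_mQ(x)^{m-1}\ge1 .
\end{gather*}
These functions are smooth and symmetric about $1/2$. We have $\lambda\psi(y)=z(y/w)$, $Q(0)=Q(1)=0$, $r(0)=1$, and $Q\le q_*$ for a constant $q_*<1$. Since $g(Q)=e^z$, we also have $r=Q/(e^z-1)$ on $(0,1)$. For $0\le y<w$ and $|\beta|\le w-y$ define
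$$K(y,\beta)=r\Big(\frac yw\Big)e^{-\lambda u(\beta,y)}\prod_{i=1}^{|\beta|-1}Q\Big(\frac{y+i}w\Big),\qquad R_y=\sum_\beta K(y,\beta).$$

Let $\PP_0$ be the law of the following random chain. Start at height $0$. At height $y<w$, add the block $\beta$ with probability $K(y,\beta)/R_y$. Given the blocks, choose the gaps independently, with $\PP_0(\nu_l=j)=(e^{z}-1)e^{-jz}$, $j\ge1$, where $z=z(y_l/w)$. By (\ref{dec}),
\begin{equation}\label{rep}
e^{-\lambda a(\Lambda)}=\Pi_w\,\PP_0(\Lambda)\prod_{l=0}^{T-1}R_{y_l},\qquad
\Pi_w:=\prod_{y=1}^{w-1}Q(y/w)^{-1}.
\end{equation}
Indeed, each height $0<y<w$, visited or not, supplies exactly one factor $Q(y/w)$ to the product of the $K$'s. Let $I_y$ be the indicator that $y$ is visited.

\begin{lemma}\label{walk}
\begin{itemize}
\item[(i)] $R_y=1+\eta(y/w)/w+O(w^{-2})$, where $\eta$ is a Lipschitz function with $\eta(1-x)=-\eta(x)$.
\item[(ii)] For Lipschitz $f$ on $[0,1]$ and $p\ge2$, the norm in $L^p(\PP_0)$ of
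$$\frac1w\sum_{l<T}f(y_l/w)-\int_0^1\frac{f(x)}{\mu(x)}\,dx$$
is $O(w^{-1/2})$.
\item[(iii)] $\PP_0(I_y=1\mid I_1,\dots,I_{y-1})\ge c$ for $1\le y\le w$. Consequently, for $\delta_y\in[0,1]$,
$$\EE_0\prod_y(1-\delta_yI_y)\le\exp\Big(-c\sum_y\delta_y\Big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Extend $Q$ to an odd function of period $2$, which has a Lipschitz derivative. The sum defining $R_y$ may then be taken over all blocks, because for $|\beta|>w-y$ the product contains $Q(1)=0$. With $x=y/w$ and $m=|\beta|$, Taylor's formula and (\ref{ubound}) give
\begin{align*}
\prod_{i=1}^{m-1}Q(x+i/w)&=Q(x)^{m-1}+\frac1w\binom m2Q(x)^{m-2}Q'(x)+O(m^4q_*^m/w^2),\\
e^{-\lambda u(\beta,y)}&=1+\frac{\tau(1-2x)X(\beta)}w+O(m^4e^{2\tau m/w}/w^2).
\end{align*}
By (\ref{cratio}), $c_m=e^{o(m)}$, so the errors can be summed. This proves (i) with
$$\eta(x)=r(x)\sum_\beta\Big\{\binom{|\beta|}2Q(x)^{|\beta|-2}Q'(x)+\tau(1-2x)X(\beta)Q(x)^{|\beta|-1}\Big\}.$$

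The same expansions show that, given the past, the step $m_l=y_{l+1}-y_l$ has uniformly exponential tails and mean $\mu(y_l/w)+O(1/w)$. The Riemann sum $w^{-1}\sum_l(f/\mu)(y_l/w)\,m_l$ differs from $\int f/\mu$ by $O(w^{-2}\sum m_l^2)$, which is $O(1/w)$ in $L^p$. Replacing each $m_l$ by its conditional mean changes the sum by a martingale with at most $w$ increments, each $O(1/w)$ in $L^p$. Burkholder's inequality gives (ii).

For (iii), let $y-m$ be the last visited height below $y$. The conditioning says that the next step is at least $m$. By (\ref{ubound}) and (\ref{cratio}), the probability of a step $m+j$ divided by that of a step $m$ is at most
$$e^{6\tau}q_*^j\,c_{m+j}/c_m\ll q_*^{j/2}.$$
Summing over $j$ proves the first claim. The second follows by successive conditioning.
\end{proof}

\begin{lemma}\label{Z}
The sum $Z=\sum_\Lambda e^{-\lambda a(\Lambda)}$ over chains of height $w$ satisfies
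$$Z\sim\Pi_w\sim\frac{\tau}{2\pi w}\,e^{w\Phi(\tau)},$$
and $e^{-\lambda a(\Lambda)}/Z\ll\PP_0(\Lambda)$.
\end{lemma}

\begin{proof}
By Lemma \ref{walk}(i), the product $\prod R_{y_l}$ in (\ref{rep}) is bounded. By (ii), its logarithm differs from $\int_0^1\eta/\mu$ by $o(1)$ in probability. This integral vanishes, since $\eta/\mu$ is antisymmetric about $1/2$. Hence $Z\sim\Pi_w$, and the last assertion follows.

Next, Stirling's formula gives
\begin{equation}\label{stir}
\prod_{y=1}^{w-1}z(y/w)=\tau^{w-1}\Big(\frac{w!}{w^w}\Big)^2\sim\frac{2\pi w}\tau\exp\Big(w\int_0^1\log z(x)\,dx\Big).
\end{equation}
The function $\log(Q/z)$ is smooth and vanishes at $0$ and $1$. By the trapezoidal rule, its sum over the points $y/w$ is $w\int_0^1\log(Q/z)+O(1/w)$. Since $\Phi=-\int_0^1\log Q$, the lemma follows.
\end{proof}

To estimate the integrand in (\ref{khin}), define for $h\in\ZZ$
$$Z(\alpha,h)=\sum_\Lambda e^{-\lambda a(\Lambda)}\,\ee\big(\alpha a(\Lambda)+hX(\Lambda)/w\big).$$

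\begin{lemma}\label{char}
Let $|\alpha|\le1/(2d)$. Then $|Z(\alpha,0)|\ll Z\exp(-c\min(w,w^5\alpha^2))$. If $h\not\equiv0\pmod w$, then $|Z(\alpha,h)|\ll Ze^{-cw}$.
\end{lemma}

\begin{proof}
Use (\ref{rep}) and condition on the visited heights. The blocks and gaps are then independent, and $\prod R_{y_l}$ is a bounded constant. By (\ref{dec}), a gap $\nu$ at height $y$ contributes the factor $\EE_0\ee(\nu\theta_y)$, where
$$\theta_y=\alpha\psi(y)-hy/w .$$
Write $\|\cdot\|$ for the distance to $\ZZ$ and put $p=e^{-z(y/w)}\ge e^{-\tau/4}$. The modulus of this factor is
$$\Big(1+\frac{4p\sin^2\pi\theta_y}{(1-p)^2}\Big)^{-1/2}\le1-c\|\theta_y\|^2 .$$
Since $\theta_0$ and $\theta_w$ are integers, Lemma \ref{walk}(iii) yields
\begin{equation}\label{V}
|Z(\alpha,h)|\ll Ze^{-cw\delta^2},\qquad \delta^2:=\frac1w\sum_{y=0}^w\|\theta_y\|^2 .
\end{equation}

Suppose first that $|\alpha|\le1/4$. If $\delta\ge1/500$ we are done, so let $\delta<1/500$. We have $\theta_y-2\theta_{y+j}+\theta_{y+2j}=-2\alpha j^2$. Taking the quadratic mean over $0\le y\le w/2$ gives
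$$\|2\alpha j^2\|\le6\delta,\qquad 1\le j\le w/4 .$$
As $|2\alpha|\le1/2$ and $24\delta<1/2$, induction along $j=1,2,4,\ldots$ shows that $|2\alpha j^2|\le6\delta$ for the powers of two up to $w/4$. Therefore $|\alpha|\le192\,\delta/w^2$, which with (\ref{V}) proves the bound for $h\equiv0$. It also gives $|\alpha\psi(y)|\le48\delta$, so the mean of $\|hy/w\|^2$ over $0\le y<w$ is at most $(49\delta)^2<1/100$. For $h\not\equiv0$ this is impossible, because that mean is at least the mean of $\pi^{-2}\sin^2(\pi hy/w)$, which is $1/(2\pi^2)$.

It remains to treat $\epsilon=0$ and $1/4<|\alpha|\le1/2$. There are two blocks of height $2$, namely $\{(0,1),(0,1)\}$ and $\{(1,2)\}$. Given a step from $y$ to $y+2$, each has probability at least $c$, and their phases differ by
$$\chi_y=\alpha(2y+2-w)+h/w=\alpha+\theta_y-\theta_{y+1}.$$
So one of $\|\chi_y\|$, $\|\theta_y\|$, $\|\theta_{y+1}\|$ is at least $1/12$. If it is the first, the pattern $(I_y,I_{y+1},I_{y+2})=(1,0,1)$ produces a factor of modulus at most $1-c$. Otherwise the pattern $(1,1,1)$ does. For $w/4\le y\le3w/4$, each pattern has conditional probability at least $c$ given $I_1,\dots,I_{y-1}$. This follows from Lemma \ref{walk}(iii), since $Q$ is bounded below there. Successive conditioning over the multiples $y$ of $3$ in this range gives $|Z(\alpha,h)|\ll Ze^{-cw}$.
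\end{proof}

We can now prove the local limit theorem.

\begin{lemma}\label{local}
Let $\omega=wn^{-1/3}$ stay in a compact subset of $(0,\infty)$. Put $\tau=\tau(\omega)$, $\lambda=\tau/w^2$ and $B^2=2w^5\Phi''(\tau)$. Then, uniformly,
\begin{gather}
M_w(n)\sim4d\,n^{-7/6}H(\omega)\,e^{n^{1/3}S(\omega)},\label{Mw}\\
\frac{M_w(n\pm d)}{M_w(n)}=\exp\Big(\pm d(\lambda+\upsilon)-\frac{d^2}{2B^2}+o(B^{-2})\Big),\label{Mratio}
\end{gather}
where $\upsilon=o(1/B)$ is the same for both signs.
\end{lemma}

\begin{proof}
Put $\xi=e^{(-\lambda+2\pi i\alpha)(w+\epsilon)}$, so that $1-|\xi|\sim\tau/w$. Detecting the congruence in (\ref{quad}) by characters, we get
$$\sum e^{-\lambda s}\ee(\alpha s)=\frac1w\sum_{h\bmod w}\frac{Z(\alpha,h)^2}{(1-\xi\ee(h/w))(1-\xi\ee(-h/w))}.$$
Lemmas \ref{Z} and \ref{char} now give, locally uniformly in $\tau>0$,
\begin{gather}
W\sim\frac{Z^2}{w(1-|\xi|)^2}\sim\frac{e^{2w\Phi(\tau)}}{4\pi^2w},\label{W}\\
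|\EE\,\ee(\alpha s)|\ll e^{-cB^2\alpha^2}+e^{-cw},\qquad|\alpha|\le1/(2d).\label{dom}
\end{gather}

By (\ref{saddle}), $n=-2w^3\Phi'(\tau)$. For real $v$, apply (\ref{W}) at $\tau$ and at $\tau-v/\sqrt w$ to obtain
$$\EE\,e^{v(s-n)/w^{5/2}}=\exp\big(v^2\Phi''(\tau)+o(1)\big).$$
Thus $(s-n)/B$ tends in law to a standard normal variable, along any sequence of admissible pairs $(n,w)$. Substitute $\alpha=v/B$ in the integral in (\ref{khin}). By (\ref{dom}) and dominated convergence,
$$p_0:=\PP(s=n)\sim d\,(2\pi B^2)^{-1/2}.$$
Together with (\ref{khin}) and (\ref{W}), this proves (\ref{Mw}).

Let $p_\pm=\PP(s=n\pm d)$. The differences $p_+-p_-$ and $p_++p_--2p_0$ are given by the same integral with the extra factors $-2i\sin(2\pi d\alpha)$ and $-4\sin^2(\pi d\alpha)$. Dominated convergence gives
$$p_+-p_-=o(p_0/B),\qquad p_++p_--2p_0\sim-d^2p_0/B^2 .$$
Since $M_w(n\pm d)/M_w(n)=e^{\pm\lambda d}p_\pm/p_0$, we obtain (\ref{Mratio}).
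\end{proof}

The proof has a useful consequence. Let $\PP_1$ be the law under which $\Lambda_1,\Lambda_2,t_0,t_1$ are independent, the chains have law $\PP_0$, and $t_0,t_1\ge0$ are geometric with ratio $|\xi|$. By Lemma \ref{Z}, (\ref{W}) and $p_0\asymp w^{-5/2}$,
\begin{equation}\label{transfer}
\text{the uniform law on quadruples of size $n$ is at most $O(w^{7/2})\,\PP_1$.}
\end{equation}

\begin{lemma}\label{classes}
Under the assumption of Lemma \ref{local}, the number of classes of size $n$ and lattice width $w$ is $\frac14M_w(n)(1+O(e^{-cw}))$.
\end{lemma}

\begin{proof}
A polygon of height $w$ has $\partial(P)\le2w+t_0+t_1\le2w+2A(P)/w$. If its size is $n$, then $A(P)\sim n/2\asymp w^3$. If it had width at most $w$ for an integer form independent of $y$, then $A(P)\le w^2$, which is false. So its lattice width is $w$, attained only by $\pm y$. The classes in question are therefore the orbits of quadruples under the group of order $4$ generated by the reflections in the two axes.

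If a quadruple has a nontrivial stabilizer, then $\Lambda_2$ equals $\Lambda_1$ or its reflection in $y=w/2$, or else $\Lambda_1$ is symmetric about $y=w/2$ up to shear. Condition on $\Lambda_2$, on the blocks of $\Lambda_1$, and on its gaps at heights $\ge w/2$. In each of the three cases, every remaining gap has at most one admissible value. In the last case this is because the slope must jump by equal amounts at heights $y$ and $w-y$. A gap takes any given value with probability at most $1-e^{-\tau/4}$. By Lemma \ref{walk}(iii), these events have $\PP_1$-probability $O(e^{-cw})$. Now apply (\ref{transfer}).
\end{proof}

\section{Explicit asymptotic formula for the enumeration of polygons}

\begin{proof}[Proof of Proposition \ref{max}]
Put $a_0=\zeta(3)/\zeta(2)$ and $J_\infty=\pi\sqrt{a_0}$, so that $\kappa_0=3J_\infty^{2/3}$. As in \cite{BDJM,BE}, the Mellin transform of $F$ is
$$\widetilde F(v)=\int_0^\infty F(\sigma)\sigma^{v-1}d\sigma=\frac{\Gamma(v)\zeta(v+1)\zeta(v-1)}{\zeta(v)},\qquad\Re v>2 .$$
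Moving the line of inversion to $\Re v=1+\gamma$ gives, for every $\gamma\in(0,1)$,
$$F(\sigma)=a_0\sigma^{-2}+E(\sigma),\qquad E(\sigma)=O(\sigma^{-1-\gamma})\quad(\sigma\to0).$$
Hence $\sqrt z\,G(z)$ is bounded and tends to $\sqrt{a_0}$ as $z\to\infty$. By dominated convergence, $J(\tau)\to J_\infty$ as $\tau\to\infty$. Also $J(\tau)\to0$ as $\tau\to0$. We claim that $\sup J>J_\infty$.

For $0<\Re p<1/2$, Fubini's theorem gives
$$\widetilde\Phi(p):=\int_0^\infty\Phi(\tau)\tau^{p-1}d\tau=\frac{\Gamma(1-p)^2}{p\,\Gamma(2-2p)}\,U(p),\qquad U(p)=\int_0^\infty F(\sigma)^pd\sigma .$$
For $\sigma\le1$ we have
$$F^p=a_0^p\sigma^{-2p}+pa_0^{p-1}\sigma^{2-2p}E+O(\sigma^{2-2\Re p-2\gamma}),$$
and the remainder vanishes identically when $p=1$. Moreover,
$$\int_0^1E\,\sigma^{v-1}d\sigma=\widetilde F(v)-\frac{a_0}{v-2}-\int_1^\infty F\sigma^{v-1}d\sigma .$$
It follows that
$$U(p)=\frac{a_0^p}{1-2p}+pa_0^{p-1}\Big(\widetilde F(3-2p)-\frac{a_0}{1-2p}\Big)+U_1(p),$$
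where $U_1$ is holomorphic in the strip $0<\Re p<3/2$ and $U_1(1)=0$. In particular $U(1)=\widetilde F(1)=0$, which cancels the simple pole of the gamma factor at $p=1$.

As $\zeta$ has no positive real zeros, the only real pole of $\widetilde\Phi$ in the strip is $p=1/2$, with principal part $J_\infty/(\frac12-p)$. On the other hand, let $\varrho$ be a zero of $\zeta$ with $\Re\varrho=1/2$. Since $\zeta(\varrho\pm1)\ne0$, the function $\widetilde\Phi$ has a pole at $(3-\varrho)/2$, which lies in the strip. Consider
$$\int_1^\infty\big(J_\infty-J(\tau)\big)\tau^{p-3/2}d\tau=\frac{J_\infty}{\frac12-p}-\widetilde\Phi(p)+\int_0^1\Phi(\tau)\tau^{p-1}d\tau .$$
The right side is regular at every real point of the strip. Landau's theorem \cite[Lemma 15.1]{MV} says that a Mellin integral of a nonnegative function is singular at its abscissa of convergence. If $J\le J_\infty$ everywhere, the left side would therefore be holomorphic in the whole strip. This contradicts the pole at $(3-\varrho)/2$ and proves the claim.

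Being analytic, $J$ thus attains its maximum $J_*>J_\infty$ on a finite set. By (\ref{saddle}) and the convexity of $\Phi$,
$$S(\omega)=\min_{\ell>0}\big(\ell+2\ell^{-1/2}J(\ell\omega^2)\big),$$
with the minimum at $\ell(\omega)=\tau(\omega)/\omega^2$. Put $\ell_*=J_*^{2/3}$. The inequality of arithmetic and geometric means on one side, and the choice $\ell=\ell_*$ on the other, give
$$3J(\tau(\omega))^{2/3}\le S(\omega)\le\ell_*+2\ell_*^{-1/2}J(\ell_*\omega^2)\le3J_*^{2/3}.$$
As $\tau(\omega)$ takes all positive values, $\max S=3J_*^{2/3}$. At a maximum of $S$ we must have $J(\ell_*\omega^2)=J_*$, so there are finitely many.
\end{proof}

The strict inequality $\kappa>\kappa_0$ allows us to discard the widths not covered by Lemma \ref{local}. For wide polygons we count edge multisets near a fixed body, in the spirit of \cite{Ba95,V,Si}.

\begin{lemma}\label{tails}
Let $\kappa_1>\kappa_0$. If $\delta>0$ is small enough, then for large $n$ at most $\exp(\kappa_1n^{1/3})$ classes of size $n$ have lattice width outside $[\delta n^{1/3},\delta^{-1}n^{1/3}]$.
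\end{lemma}

\begin{proof}
There are $O(n)$ classes of size $n$ and width $1$. For $2\le w\le\delta n^{1/3}$, take $\tau=w^3/n\le1$ and $\lambda=\tau/w^2$. There are $e^{O(w)}$ sequences of blocks. For each of them, (\ref{dec}), (\ref{ubound}) and the equality in (\ref{stir}) bound the sum of $e^{-\lambda a}$ over the gaps by
$$e^{2\tau}\prod_{y=1}^{w-1}z(y/w)^{-1}\le e^{2\tau}(e^2/\tau)^w .$$
The sums over $t_0,t_1$ contribute $O(w^2/\tau^2)$, and $e^{\lambda n}=e^w$. So (\ref{khin}) gives $M_w(n)\le(C_1n/w^3)^{3w}$ with an absolute constant $C_1$. The total over these $w$ is $\exp(O(\delta\log(1/\delta))n^{1/3})$.

Now let the lattice width be $w>\delta^{-1}n^{1/3}$, and take a representative $P$ of height $w$. Let $l$ be the length of its longest horizontal chord, so that $A(P)\ge lw/2$. After a shear, some segment from the bottom to the top of $P$ has horizontal extent at most $w/2$. The horizontal width $w'$ of $P$ then satisfies $w\le w'\le w/2+2l$. Hence $w'\le4l$ and $ww'\le8A(P)$. Also $\partial(P)\le4w'\le32A(P)/w$, so $2A(P)\sim n$. There are $O(n^2)$ pairs $(w,w')$, and we fix one.

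Let $D(x,y)=(x/w',y/w)$. After a translation, $DP$ lies in the unit square and has area at least $1/8$. Fix $\gamma>0$. By Blaschke's selection theorem there is a finite family of convex bodies, depending only on $\gamma$, such that each $DP$ lies in a member $L$ with $A(L)\le(1+\gamma)A(DP)$. Fix $L$ and place the origin at its Santal\'o point. Let $h$ be its support function and $L^\circ$ its polar body.

We use two facts from \cite{Sch}. The first is the Blaschke--Santal\'o inequality $A(L)A(L^\circ)\le\pi^2$. The second is the monotonicity of mixed area, which gives
$$\sum_vh\big((Dv)^\perp\big)\le2A(L).$$
Here $v$ runs, with multiplicity, over the primitive vectors of the positively oriented boundary of $P$, and $\perp$ is clockwise rotation through a right angle. This multiset determines $P$ up to translation. For any $t>0$, the logarithm of the number of polygons assigned to $L$ is therefore at most
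\begin{equation}\label{wide}
2tA(L)+\sum_{v\text{ primitive}}f(tDv),\qquad f(v)=-\log\big(1-e^{-h(v^\perp)}\big).
\end{equation}

As $\varepsilon_1,\varepsilon_2\to0$, at any relative rate,
$$\varepsilon_1\varepsilon_2\sum_{v\text{ primitive}}f(\varepsilon_1v_1,\varepsilon_2v_2)\to\frac1{\zeta(2)}\int f=2a_0A(L^\circ).$$
Indeed, by M\"obius inversion, primitive points have asymptotic density $1/\zeta(2)$ in $[1,x_1]\times[1,x_2]$ as $\min(x_1,x_2)\to\infty$. This handles compact sets avoiding the origin. Further, $f$ is bounded by an integrable decreasing function of $|v|$. Comparing each point off the axes with the adjacent mesh cell towards the origin shows that neighbourhoods of $0$ and $\infty$ contribute uniformly little. The four primitive vectors on the axes contribute $o(1)$.

Take $t=u/A(L)$ with $u=(\pi^2a_0n)^{1/3}$. The mesh sizes $t/w'$ and $t/w$ are $O(\delta)$. For small $\delta$ and large $n$, (\ref{wide}) is at most
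$$2u+(1+\gamma)\frac{2\pi^2a_0\,ww'A(L)}{u^2}\le2u+(1+\gamma)^3u\le(1+\gamma)^3\kappa_0n^{1/3}.$$
Choosing $\gamma$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\kappa_1\in(\kappa_0,\kappa)$. Take $\delta$ so small that $\Omega\subset[\delta,1/\delta]$ and Lemma \ref{tails} holds with $2\delta$. By Lemmas \ref{local}, \ref{classes} and \ref{tails}, for $n'\in\{n,n\pm d\}$,
\begin{equation}\label{sum}
N(n')=\frac14\big(1+O(e^{-cn^{1/3}})\big)\sum_{\delta\le wn^{-1/3}\le1/\delta}M_w(n').
\end{equation}
Insert (\ref{Mw}). The points $\omega=wn^{-1/3}$ have spacing $n^{-1/3}$. At a zero of $\kappa-S$ of order $2k'$, the peak of $e^{n^{1/3}S}$ has width $n^{-1/(6k')}\ge n^{-1/6}$. Laplace's method therefore applies to the sum and to the integral, and gives both relations in (\ref{formula}).
\end{proof}

\section{Ratio limit laws and typical polygons}

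\begin{proof}[Proof of Theorem \ref{ratio}]
Give each $w$ in (\ref{sum}) a probability proportional to $M_w(n)$. Write $\langle\cdot\rangle$ and ${\rm Var}$ for the resulting mean and variance.

Recall that $\ell(\omega)=\tau(\omega)/\omega^2$, so that $\lambda=n^{-2/3}\ell(\omega)$. Differentiating $S$ and (\ref{saddle}) gives
\begin{equation}\label{ell}
\ell=\frac{S-\omega S'}3,\qquad
\frac1{B^2}=n^{-5/3}\,\frac{\tau'(\omega)}{3\omega}=n^{-5/3}\Big(\frac{2\ell}3-\frac{\omega^2S''}9\Big).
\end{equation}
By (\ref{Mw}), $\omega$ concentrates at the maxima of $S$, where $\ell=\kappa/3$. Averaging (\ref{Mratio}) proves the first assertion.

For the second, put $Y=n^{1/6}(\ell(\omega)-\kappa/3)$ and
$$x_w=d\Big(\lambda+\upsilon-\frac\kappa3n^{-2/3}\Big)=d\,n^{-5/6}\big(Y+o(1)\big).$$
We have $x_w=O(n^{-2/3})$ and $B^{-2}=O(n^{-5/3})$. Expanding (\ref{Mratio}) to second order and using (\ref{sum}), we find
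\begin{equation}\label{second}
\frac{N(n+d)N(n-d)}{N(n)^2}=1+{\rm Var}(x_w)-d^2\langle B^{-2}\rangle+o(n^{-5/3}).
\end{equation}

Condition on $\omega$ lying in a small neighbourhood of a maximum $\omega_*$ of $S$, and apply Laplace's method. Suppose first that $S''(\omega_*)<0$. Then $n^{1/6}(\omega-\omega_*)$ is asymptotically normal with mean $0$ and variance $1/|S''(\omega_*)|$, and its moments converge. By (\ref{ell}), $Y$ has mean $o(1)$ and second moment $\omega_*^2|S''(\omega_*)|/9+o(1)$.

Suppose next that $\kappa-S$ vanishes to order $2k'\ge4$ at $\omega_*$. Then $Y=O(n^{1/6}|\omega-\omega_*|^{2k'-1})$. Its second moment is $O(n^{(1-k')/(3k')})=o(1)$, so the same conclusion holds with $S''(\omega_*)=0$.

The complement of these neighbourhoods has exponentially small probability. Hence $\langle Y^2\rangle=O(1)$ and
$${\rm Var}(Y)+\langle\omega^2S''\rangle/9\to0 .$$
By (\ref{ell}), the right side of (\ref{second}) is $1-d^2n^{-5/3}(2\kappa/9+o(1))$.
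\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Part (i) follows from (\ref{Mw}) and Lemmas \ref{classes} and \ref{tails} by Laplace's method.

For (ii), by Lemma \ref{classes} we may consider a uniform quadruple of height $w$ and size $n$. By (\ref{transfer}), we may discard events of $\PP_1$-probability $o(w^{-4})$. In particular we may assume $t_0,t_1\le w^{3/2}$.

Fix $x_0\in(0,1)$. Replacing every slope of a chain by its integer part moves the chain horizontally by at most $w$. The horizontal distance between the chain and its chord at height $x_0w$ is therefore
$$w\sum_{l=1}^{T-1}\nu_l\,\Delta(x_0,y_l/w)+O(w).$$
Given the visited heights, the summands are independent. They have uniformly bounded moments of every order, because $\Delta(x_0,x)\le x(1-x)$. Their means are $f(y_l/w)$, where $f(x)=\Delta(x_0,x)/(1-e^{-z(x)})$ is Lipschitz on $[0,1]$. Also
$$(1-e^{-z})\mu=\frac{Qg'(Q)}{g(Q)}=\frac1{|G'(z)|},\qquad\text{so that}\quad\int_0^1\frac f\mu=f_\tau(x_0).$$
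By Burkholder's inequality and Lemma \ref{walk}(ii), the distance divided by $w^2$ equals $f_\tau(x_0)+O(w^{-1/2})$ in every $L^p(\PP_0)$. A deviation of any fixed size thus has probability $O(w^{-5})$.

Apply this to both sides of the polygon, on a fine finite grid of points $x_0$. The distances are concave functions that vanish at both ends, so the approximation is uniform in $x_0$. Finally, a shear makes $|X(\Lambda_1)|\le w$. After a translation, both chords lie within $O(w^{3/2})$ of the vertical axis, and (ii) follows.
\end{proof}

\section{Asymptotics for centrally symmetric polygons}

We prove Theorem \ref{symm}. Up to translations and shears, a centrally symmetric polygon of height $w$ is determined by its left side $\Lambda$ and the common length $t\ge0$ of its horizontal edges. Its centre is a lattice point exactly when $w$ is even and $t\equiv X(\Lambda)\pmod2$. In that case $s/2=a(\Lambda)+(w+\epsilon)t$ is a multiple of $d$. With $\xi$ as before, the sum over such pairs is
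$$\sum e^{-\lambda s/2}\ee(\alpha s/2)=\frac12\Big(\frac{Z(\alpha,0)}{1-\xi}+\frac{Z(\alpha,w/2)}{1+\xi}\Big).$$

By Lemmas \ref{Z} and \ref{char}, this is asymptotic to $e^{w\Phi(\tau)}/(4\pi)$ at $\alpha=0$, and the characteristic function of $s/2$ satisfies (\ref{dom}). Choose $\tau=\tau(\omega)$, so that $n/2=-w^3\Phi'(\tau)$. As in Lemma \ref{local}, $s/2$ obeys a local limit theorem with centre $n/2$ and variance $w^5\Phi''(\tau)$. The number of pairs of size $n$ is therefore asymptotic to
$$\frac{d\,e^{n^{1/3}S(\omega)/2}}{4\pi\sqrt{2\pi w^5\Phi''(\tau)}} .$$

The group in Lemma \ref{classes} now acts through a quotient of order $2$. Its fixed pairs have a symmetric chain $\Lambda$, and the argument given there shows that they form an exponentially small fraction. So the number of classes is asymptotically half the number of pairs.

The bound for narrow polygons in Lemma \ref{tails} applies unchanged. For wide polygons, centre $P$ at the origin and take the bodies $L$ symmetric about it. The polygon is determined by the multiplicities of one vector from each pair $\pm v$, so both terms in (\ref{wide}) are halved. Widths outside $[\delta n^{1/3},\delta^{-1}n^{1/3}]$ thus contribute at most $\exp(\kappa_1n^{1/3}/2)$. Summing over even $w$ by Laplace's method proves Theorem \ref{symm}. \qed

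\end{document}
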